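# The border Comon conjecture fails for general symmetric tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The border Comon conjecture asserts that the border rank of a complex symmetric tensor equals its symmetric border rank. We disprove it in every order $d\ge3$. In all sufficiently large dimensions a general symmetric tensor is a counterexample, and the two border ranks differ by a factor bounded away from $1$. The conjecture also fails, again by a constant factor, for concise tensors of minimal border rank.

## 1. Introduction

We work over $\mathbb C$ and regard tensors of order $d$ as $d$-linear forms. The *border rank* $\underline R(F)$ is the least $r$ such that $F$ is a limit of sums of $r$ tensors $\ell_1\otimes\dots\otimes\ell_d$. For symmetric $F$, the *symmetric border rank* $\underline R_S(F)$ is defined in the same way with summands $\ell^{\otimes d}$. Polarization gives
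$$\underline R(F)\le \underline R_S(F)\le 2^{d-1}\underline R(F).\tag{1}$$
Neither quantity increases under pullback by a linear map. A symmetric tensor $F$ on $\mathbb C^m$ is *concise* if $F(v,\cdot,\dots,\cdot)=0$ implies $v=0$. In that case $\underline R(F)\ge m$, and $F$ has *minimal border rank* if equality holds.

### Previous results

Comon, Golub, Lim and Mourrain [CGLM] asked whether rank and symmetric rank agree, and proved this generically in some ranges. The equality is false in general. Shitov introduced a method for building counterexamples [S18]; his first example contained an error, and a later construction is in [S24]. Lovitz [Lo] found a $27\times27\times27$ example, and Li [Li] obtained gaps of two and three. These are special tensors. Equality holds for general tensors of small symmetric rank [COV], and it has been expected to hold for a general symmetric tensor [CMM].

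The border version, $\underline R=\underline R_S$, was posed in 2008 [Oe] and has remained open, even for minimal border rank [MV]. It is known when $d\ge2\underline R(F)-1$ [BGL]. For concise tensors on $\mathbb C^m$ of minimal border rank, it is known for $1$-generic tensors of order three [La, Prop. 5.6.1.6]. Mańdziuk and Ventura [MV] proved it for such tensors when they are tame or sharp, and when $m\le d+1$.

### New results

Put
$$g(n)=\frac1n\binom{n+d-1}{d}.$$
The tensors on $\mathbb C^n$ with $\underline R_S\le r$ form a variety of dimension at most $rn$. Hence a general symmetric tensor has $\underline R_S\ge g(n)$. By the Alexander–Hirschowitz theorem [AH], its symmetric border rank is $\lceil g(n)\rceil$ when $d\ge3$ and $n\ge6$.

**Theorem A.** *For every $d\ge3$ there is $c_d>0$ such that, for all sufficiently large $n$, every symmetric tensor $F$ of order $d$ on $\mathbb C^n$ satisfies*
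$$\underline R(F)\le(1-c_d)\,g(n).$$
*In particular, $\underline R(F)\le(1-c_d)\,\underline R_S(F)$ on a Zariski dense open set of symmetric tensors.*

**Theorem B.** *For every $d\ge3$ there is $c'_d>0$ such that, for infinitely many $m$, some concise symmetric tensor $F$ of order $d$ on $\mathbb C^m$ with integer entries satisfies*
$$\underline R(F)=m,\qquad \underline R_S(F)\ge(1+c_d')\,m.$$

By (1), both gaps have the largest possible order of magnitude. Our constants are very small and our dimensions very large. We do not decide whether rank and symmetric rank agree for a general symmetric tensor. Theorem A shows that no lower bound on border rank can prove that they do.

### Method

We start from a symmetric decomposition of zero and perturb its $d$ tensor factors differently, with roots of unity as weights. The first-order term cancels, and the second-order term is nevertheless symmetric (§§2–3). We arrange that the resulting family of tensors has more parameters than symmetric decompositions of the same length can supply (§§4–6). This gives Theorem B. Adding general powers until the family fills the whole space gives Theorem A (§7).

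Perturbing a linear relation among powers is also the source of the wild forms in [BB, HMV]. Decompositions of zero and amplification by tensor products are used for maximal rank in [BM]. Other borrowed ideas are credited where they occur. The proofs are self-contained and use no machine computation. Throughout, $d\ge3$ is fixed.

## 2. A finite template

For a finite abelian group $\Gamma$, write $\hat\Gamma=\Gamma\cup(y+\Gamma)\subset\Gamma\oplus\mathbb Zy$. We call the elements of $\hat\Gamma$ *classes*. Tuples may have repeated entries and are listed up to order.

**Lemma 1.** *There are a finite abelian group $\Gamma$, an element $\varepsilon\in\Gamma$ of order two, and sets $\Psi\subset T\subset\hat\Gamma$ as follows. The set $T$ consists of*

- *three distinct **thin** classes $\alpha=0,\beta,\beta'\in\Gamma\setminus\{\varepsilon\}$, with $\beta\in\Psi$ and $\beta'\notin\Psi$;*
- *two **cothin** classes $\gamma_\alpha=y$ and $\gamma_\beta=\gamma_{\beta'}=y+\varepsilon$;*
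- *further classes, called **full**, including a class $a\in\Gamma$.*

*Moreover:*

**(T1)** *The only $(d-1)$-tuple in $T$ with sum $0$ is $(\alpha,\dots,\alpha)$. Those with sum $\varepsilon$ are $(\beta,\dots,\beta)$ and $(\beta',\dots,\beta')$.*

**(T2)** *The $d$-tuples in $T$ with sum $y$ are exactly $(\kappa,\dots,\kappa,\gamma_\kappa)$ with $\kappa$ thin.*

**(T3)** *For every $e\in\hat\Gamma\setminus T$ there are $e_2,\dots,e_d\in T$ with $e+e_2+\dots+e_d=y$, such that none is cothin and $e_d$ is full.*

**(T4)** *A $d$-tuple in $T$ with sum $y+\varepsilon$ either consists of one cothin and $d-1$ thin classes, or has all its entries in $\Psi$, or has none in $\Psi$.*

*Proof.* Let $\Lambda=\mathbb Z/(2d-2)\times\mathbb Z/(d-1)\times(\mathbb Z/d^2)^2$, and put
$$\varepsilon=(d-1,0,0,0),\quad\beta=(1,0,0,0),\quad\beta'=(1,1,0,0),\quad a=(0,0,1,0),\quad b=(0,0,0,1).$$
Call $\alpha=0,\beta,\beta',a,b$ the *core*. Define
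$$\Pi_b=\{\beta,b\}+(d-2)b,\qquad \Pi=\Pi_b\cup\big(\{\alpha,\beta',a\}+(d-2)a\big),$$
$$\Xi=\Lambda\setminus\big(\{0,\varepsilon\}\cup\Pi\cup(\Pi+\varepsilon)\big).$$
Comparing coordinates gives three facts about sums of $d-1$ core elements. The representations of $0$ and $\varepsilon$ are those in (T1). Each element of $\Pi$ has only its displayed representation. No element of $\Pi+\varepsilon$ has a representation.

Let $\Gamma=\Lambda\oplus(\mathbb Z/d^2)z\oplus(\mathbb Z/d^2)z'$ and
$$T_0=\{\alpha,\beta,\beta',a,b\}\cup\{z,z+\varepsilon,z',z'+\varepsilon\}\cup\big(\Xi-(d-2)z\big).$$
The non-core part of $T_0$ is invariant under adding $\varepsilon$. Let $\Sigma$ be the set of sums of $d-1$ elements of $T_0$.

Suppose such a sum lies in $\Lambda$ and uses a non-core element. Its $z$- and $z'$-coordinates force it to use $d-2$ elements of $\{z,z+\varepsilon\}$ and one of $\Xi-(d-2)z$. The sum therefore lies in $\Xi$, and every element of $\Xi$ arises this way. So the three facts remain true for $T_0$, and
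$$\{\sigma\in\Sigma:\sigma+\varepsilon\notin\Sigma\}=\Pi.\tag{2}$$

Set
$$T=T_0\cup\{y,y+\varepsilon\}\cup\{y-\sigma:\sigma\in\Gamma\setminus\Sigma\},\qquad \Psi=\{\beta,b\}\cup(y+\varepsilon-\Pi_b).$$
Then (T1) and (T2) follow. A tuple as in (T4) that contains a cothin class has all other entries thin, by (T1). If it contains no cothin class, then by (2) it consists of the representation of some $\sigma\in\Pi$ together with $y+\varepsilon-\sigma$. This proves (T4).

For (T3), first let $e=y-\sigma$, so that $\sigma\in\Sigma\setminus\{0,\varepsilon\}$. If $\sigma$ has a representation by thin classes only, then $\sigma\in\Xi$, so it also has one using $z$. In either case it has a representation containing a full class.

Now let $e\in\Gamma\setminus T_0$. It suffices to find $d-2$ elements of $T_0$ whose sum with $e$ is not in $\Sigma$. Suppose there are none. Taking copies of $\alpha$ shows that $e\in\Sigma$, so its $z'$-coordinate lies in $\{0,\dots,d-1\}$. A representation of $e+(d-2)z'$ must then use at least $d-2$ elements of $\{z',z'+\varepsilon\}$. Hence $e\in T_0+\{0,\varepsilon\}$, and so $e+\varepsilon$ is a core element. But then $e+(d-2)a$ or $e+(d-2)b$ lies in $\Pi+\varepsilon$, which is disjoint from $\Sigma$. This is a contradiction. ∎

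## 3. A nonsymmetric degeneration with a symmetric limit

Let $Z$ be a finite set, let $\mathcal R=\mathbb C^Z$ with pointwise multiplication, and put $\lambda(r)=\sum_{z\in Z}r(z)$. Orthogonal complements refer to the pairing $\lambda(rr')$.

Let $P\subset\mathcal R$ be a subspace containing $1$, and let $P^j$ be the span of its $j$-fold products. Call $P$ *closed* if $rP^{d-2}\subset P^{d-1}$ implies $r\in P$. Call a symmetric $d$-linear form $\theta$ on $P$ *admissible* if
$$\theta(p_1,\dots,p_d)=\lambda\big(\varphi_\theta(p_1)p_2\cdots p_d\big)$$
for some linear map $\varphi_\theta:P\to\mathcal R$.

Let $A=\bigoplus_{e\in\hat\Gamma}\mathcal R[e]$ be a direct sum of copies of $\mathcal R$, of dimension $m=|\hat\Gamma||Z|$. Define
$$\Phi(r_1[e_1],\dots,r_d[e_d])=\begin{cases}\lambda(r_1\cdots r_d)&\text{if }e_1+\dots+e_d=y,\\0&\text{otherwise.}\end{cases}$$
The Fourier transform on $\Gamma$ splits $\Phi$ into $m/2$ copies of the tensor of the binary form $x_0^{d-1}x_1$, which has border rank two. Hence $\underline R(\Phi)\le m$.

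Let $V=\bigoplus_{e\in T}V_e[e]$, where $V_e$ is $P$, $(P^{d-1})^\perp$ or $\mathcal R$ according as $e$ is thin, cothin or full. By (T2), $\Phi$ vanishes on $V^d$.

For admissible $\theta$, let $G_\theta$ be the symmetric form on $V$ with
$$G_\theta(p_1[\alpha],p_2[\beta],\dots,p_d[\beta])=\theta(p_1,\dots,p_d),$$
and with value zero on all other unordered tuples of classes. On the $m$-dimensional space $V\oplus A/V$, define the symmetric tensor
$$F_\theta(v_1+u_1,\dots,v_d+u_d)=G_\theta(v_1,\dots,v_d)+\sum_{j=1}^d\Phi(v_1,\dots,u_j,\dots,v_d).$$

**Proposition 2.** *We have $\underline R(F_\theta)\le m$. If $P$ is closed, then $F_\theta$ is concise.*

*Proof.* Identify $A/V$ with a complement of $V$ in $A$. Define $\varphi,\psi:V\to A$ by
$$\varphi(p[\alpha])=\varphi_\theta(p)[y],\qquad \psi(r[e])=r[e+\varepsilon]\quad(e\in\Psi),$$
and by zero on the other summands. Let $\omega$ be a primitive $d$-th root of unity. For $j=1,\dots,d$, put
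$$L_j(v+u)=v+t\omega^j\varphi(v)-t\omega^{-j}\psi(v)+t^2u.$$
We claim that
$$\Phi(L_1\cdot,\dots,L_d\cdot)=t^2F_\theta+O(t^3),\tag{3}$$
which implies the bound on border rank. The claim is clear when some argument lies in $A/V$. So take arguments $v_j=r_j[e_j]\in V$. The constant term is zero.

*Order $t$.* By (T1), applying $\varphi$ in position $j$ gives zero unless all classes are $\alpha$. In that case it gives $\theta(r_1,\dots,r_d)$, independently of $j$. Applying $\psi$ in position $j$ gives $\lambda(r_1\cdots r_d)$ if $e_j\in\Psi$ and $\sum e_l=y+\varepsilon$, and zero otherwise. By (T4) this is also independent of $j$; in the first case of (T4), $\lambda(r_1\cdots r_d)=0$. Since $\sum\omega^j=\sum\omega^{-j}=0$, the term of order $t$ vanishes.

*Order $t^2$.* Applying $\varphi$ in two positions gives zero, because the $y$-coordinates sum to at least two. Applying $\psi$ in two positions gives zero, because $2\varepsilon=0$ and $\Phi$ vanishes on $V^d$.

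Now apply $\varphi$ in position $j$ and $\psi$ in position $l\ne j$. By (T1), and since $\beta'\notin\Psi$, the result is zero unless $e_j=\alpha$ and all other classes are $\beta$. In that case it is $\theta(r_1,\dots,r_d)$. The total coefficient is
$$-\sum_{l\ne j}\omega^{j-l}=1$$
for every $j$. This proves (3).

Suppose that $P$ is closed and $F_\theta(v+u,\cdot,\dots,\cdot)=0$. Taking one further argument in $A/V$ and the others equal to $1[\alpha]$ gives $\Phi(v,A,1[\alpha],\dots,1[\alpha])=0$. Thus $v=0$, and so $\Phi(u,V,\dots,V)=0$.

Write $u=\sum u_e[e]$. If $e\notin T$, then (T3) gives $u_e=0$. If $e$ is cothin, then $u_e\perp P^{d-1}$. If $e$ is thin, then $u_eP^{d-2}\subset P^{d-1}$, so $u_e\in P$. Hence $u\in V$, that is, $u=0$ in $A/V$. ∎

We need a space $P$ that has many admissible forms and for which $F_0$ has few infinitesimal symmetries. We build it from rank-one matrices over $\mathbb F_2$.

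## 4. Rank-one matrices over $\mathbb F_2$

In §§4–5, the integer $\nu$ tends to infinity, $q=4^\nu$, and implied constants depend only on $d$.

Let $\mathcal M$ be the additive group of $\nu\times\nu$ matrices over $\mathbb F_2$. Let $D_j$ be the set of matrices of rank at most $j$, which is the $j$-fold sumset of $D_1$. Counting rank factorizations gives
$$|D_j|=(1+o(1))\,q^j/|\mathrm{GL}_j(\mathbb F_2)|.\tag{4}$$
Call $(x,\sigma)\in D_1\times D_{d-1}$ *degenerate* if $x+\sigma$ has rank less than $d$. This requires that $\sigma\in D_{d-2}$, or that the row or column space of $x$ lies in that of $\sigma$. So there are $o(q^d)$ degenerate pairs.

A *decomposition* of a matrix $M$ of rank $d$ is an ordered $d$-tuple in $D_1$ with sum $M$. The entries of decompositions form the set $E(M)=\{x\in D_1:M+x\in D_{d-1}\}$.

**Lemma 3.** *Let $M$ have rank $d$, and let $f_1,\dots,f_d$ be functions from $E(M)$ to a complex vector space. If $\sum_jf_j(x_j)$ has the same value on all decompositions of $M$, then every $f_j$ is constant.*

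*Proof.* It suffices to treat $f_1$. The row and column spaces of all summands lie in those of $M$. So we may take $M$ to be the identity of $\mathbb F_2^d$, and then $E(M)=\{v\otimes\ell:\ell(v)=1\}$.

Fix $\ell\ne0$ and $0\ne u\in\ker\ell$. For $v$ with $\ell(v)=1$, put
$$\Delta(v)=f_1((v+u)\otimes\ell)-f_1(v\otimes\ell).$$
If $\ell'(v)=0$ and $\ell'(u)=1$, then
$$v\otimes\ell+u\otimes\ell'=(v+u)\otimes\ell+u\otimes(\ell+\ell')$$
is an idempotent of rank two. Completing both sides to decompositions by the same terms gives
$$\Delta(v)=f_2(u\otimes\ell')-f_2(u\otimes(\ell+\ell')).$$

Since $d\ge3$, there is $v'\notin\{v,v+u\}$ with $\ell(v')=1$. The vectors $v,v',u$ are independent, so one $\ell'$ serves for both $v$ and $v'$. Hence $\Delta(v)=\Delta(v')$, and likewise $\Delta(v+u)=\Delta(v')$. But $\Delta(v+u)=-\Delta(v)$, so $\Delta=0$.

Thus $f_1(v\otimes\ell)$ does not change when only $v$ varies. By transposition, it does not change when only $\ell$ varies. Any two nonzero vectors admit a common $\ell$ taking the value $1$ on both. Hence $f_1$ is constant. ∎

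We next use the rank-metric code of Delsarte and Gabidulin [De, Ga]. Identify $\mathcal M$ with $\mathbb F\otimes_{\mathbb F_2}\mathbb F$, where $\mathbb F=\mathbb F_{2^\nu}$. Define an additive map
$$\pi:\mathcal M\to W=\mathbb F^{2d-2},\qquad \pi(\xi\otimes\zeta)=\big(\xi\zeta^{2^i}\big)_{0\le i\le2d-3}.$$
If $\zeta_1,\dots,\zeta_{2d-2}$ are independent over $\mathbb F_2$, the Moore matrix $(\zeta_j^{2^i})$ is invertible. So $\pi$ is surjective, and its kernel contains no nonzero matrix of rank at most $2d-2$. In particular, $\pi$ is injective on $D_{d-1}$.

Note that $|W|=q^{d-1}$. Put
$$K_j=\pi(D_j),\qquad K=K_1,\qquad C=W\setminus K_{d-1},$$
and identify $K$ with $D_1$. Let $\boldsymbol\sigma\in W$ be the sum of $d-2$ independent uniform elements of $K$. Define
$$K^+=\{w\in W:\Pr(w+\boldsymbol\sigma\in C)\le1/2\}.$$
This set contains $K$.

**Lemma 4.** *For large $\nu$:*

*(a) $|K^+|=O(q)$.*

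*(b) Let $\eta\in W$ and $\emptyset\ne X\subset W$. If $\Pr(x+\eta+\boldsymbol\sigma\in X)\ge1/(4\nu)$ for all $x\in X$, then $|X|\ge|W|/(8\nu)$.*

*Proof.* A nontrivial character of $W$ takes the value $(-1)^{\operatorname{Tr}(\xi Q(\zeta))}$ at $\pi(\xi\otimes\zeta)$, where $Q$ is a nonzero polynomial of degree at most $2^{2d-3}$. Its sum over all $\xi,\zeta$ is $2^\nu$ times the number of roots of $Q$. Its average over $K$ is therefore $O(q^{-1/2})$. So the operator $\mathcal Au(w)=\mathbb E\,u(w+\boldsymbol\sigma)$ has $\ell^2$-norm $\varrho=O(q^{-(d-2)/2})$ on functions of mean zero.

By (4), $K_{d-1}$ has density at most $1/4$ in $W$. Let $u$ be its indicator function minus its density. Then $\mathcal Au\ge1/4$ on $K^+$, so $|K^+|/16\le\varrho^2|W|=O(q)$. Part (b) follows from
$$\frac{|X|}{4\nu}\le\langle 1_{X+\eta},\mathcal A1_X\rangle\le\frac{|X|^2}{|W|}+\varrho|X|.\qquad∎$$

**Lemma 5.** *For large $\nu$ there is a set $J$ with $K\subset J\subset W$ such that:*

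**(J1)** *$|J|=O(|W|/\nu)$ and $|J\cap C\cap K^+|=o(q)$.*

**(J2)** *For all $\zeta\ne0$ and $w_1,w_2,w_3\in W$, some $k\in\pi(\mathbb F\otimes\zeta)\subset K$ has $k+w_1,k+w_2,k+w_3\in J$.*

**(J3)** *$\Pr(w+\boldsymbol\sigma\in J)\ge1/(4\nu)$ for all $w$, and $\Pr(w+\boldsymbol\sigma\in C\cap J)\ge1/(4\nu)$ for all $w\notin K^+$.*

*Proof.* Select each element of $W$ independently with probability $1/\nu$, and then add $K$. By Markov's inequality and Lemma 4(a), (J1) holds with probability at least $1/2$.

For an instance of (J2), at least $2^\nu/4$ choices of $k$ give pairwise disjoint sets $\{k+w_1,k+w_2,k+w_3\}$. So the instance fails with probability at most $(1-\nu^{-3})^{2^\nu/4}$.

Every value of $\boldsymbol\sigma$ has probability at most $1/|K|$. By Hoeffding's inequality, an instance of (J3) fails with probability at most $\exp(-|K|/(8\nu^2))$. There are only $2^{O(\nu)}$ instances in all. ∎

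## 5. The kernel estimate

Let $I=\hat\Gamma\times W$ and $\tau=(y,0)$. For $e\in T$, let $S_e$ be $K$, $C$ or $W$ according as $e$ is thin, cothin or full. Put
$$S=\bigcup_{e\in T}\{e\}\times S_e,\qquad U=I\setminus S,\qquad \mathcal J=\hat\Gamma\times J,\qquad Y=I\setminus\big(\{\alpha,\beta,\beta'\}\times K^+\big).$$
By (T2), no $d$-tuple in $S$ has sum $\tau$.

We define symmetric tensors $f$ and $g_\theta$ on $\mathbb C^I$ by their entries.

- The entry $f(i_1,\dots,i_d)$ is $1$ if $\sum i_l=\tau$ and exactly one $i_l$ lies in $U$. Otherwise it is $0$.
- For $\theta:D_d\to\mathbb C$, the entry of $g_\theta$ at any permutation of $((\alpha,x_1),(\beta,x_2),\dots,(\beta,x_d))$, with $x_l\in K=D_1$, is $\theta(x_1+\dots+x_d)$. Here the sum is taken in $\mathcal M$. All other entries are $0$.

For a linear map $X:\mathbb C^{\mathcal J}\to\mathbb C^Y$, let $\rho_j(X)$ be the tensor on $\mathbb C^{\mathcal J}$ obtained from $f$ by applying $X$ to the $j$-th argument. Put $\rho=\sum_j\rho_j$.

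**Proposition 6.** *For large $\nu$:*

*(a) If $v\in\mathbb C^Y$ and $f(v,i_2,\dots,i_d)=0$ for all $i_2,\dots,i_d\in\mathcal J$, then $v=0$.*

*(b) The space of pairs $(X,\theta)$ with $\rho(X)+g_\theta=0$ has dimension $o(q^d)$.*

*Proof of (a).* We first show:

$(*)$ Every $(e,w)\in U\cap Y$ can be completed to a $d$-tuple with sum $\tau$ by elements of $S\cap\mathcal J$.

If $e\notin T$, use the classes from (T3) with $W$-coordinates $k,0,\dots,0,w+k$, where $k$ is supplied by (J2). If $e$ is cothin, then $w\in K_{d-1}$, and we use $d-1$ elements of a thin class. If $e$ is thin, then $w\notin K^+$, and we use (J3).

An element $(e,w)\in S$ is completed by $(a,k)$, $(y-e-a,w+k)$ and $d-3$ copies of $(\alpha,0)$. By (J2) these can be taken in $\mathcal J$, and the second necessarily lies in $U$.

So every index in $Y$ occurs in a nonzero entry of $f$ whose other indices lie in $\mathcal J$. Those other indices determine it, which proves (a).

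*Proof of (b).* We first bound $\ker\rho$. Split $X$ into homogeneous parts. The part of degree $h=(h_0,\eta)\in(\Gamma\oplus\mathbb Zy)\times W$ sends the basis vector $i$ to $c(i)$ times the basis vector $i+h$, where $c(i)=0$ unless $i+h\in Y$. Only $O(q^{d-1})$ degrees occur.

Split each part further into three types:

- type 0 sends $S$ to $U$;
- type 1 sends $S$ to $S$ and $U$ to $U$;
- type 2 sends $U$ to $S$.

The part of degree $h$ and type $j$ contributes to $\rho(X)$ only at tuples with sum $\tau-h$ and exactly $j$ entries in $U$. Hence $\rho(X)=0$ means that the coefficient function $c$ of each part satisfies
$$c(i_1)+\dots+c(i_d)=0\tag{5}$$
at all such tuples in $\mathcal J$.

**Step 1: types 1 and 2.** Let $i=(e,w)$ and $i'=(e,w')$ lie in $\mathcal J$, with $i+h,i'+h\in S$. Assume both lie in $S$ for type 1, and both in $U$ for type 2. Put
$$p=(a,k),\qquad p'=(a,k+w+w'),\qquad v=\tau-h-i-p,\qquad v'=\tau-h-i'-p.$$
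By (J2) we can choose $k$ so that all four lie in $\mathcal J$. Necessarily $v,v'\in U$. Apply (5) to
$$(i,p,v),\quad(i',p',v),\quad(i,p',v'),\quad(i',p,v'),$$
each padded with $d-3$ copies of $(\alpha,0)$. The alternating sum gives $c(i)=c(i')$.

For type 1, the values of $c$ on $U$ are determined by its values on $S$, by $(*)$. So types 1 and 2 contribute $O(1)$ dimensions in each degree, and $O(q^{d-1})$ in all.

**Step 2: type 0, regular classes.** For $e\in T$, write $c_e(x)=c(e,x)$, a function on $S_e\cap J$. Equation (5) becomes
$$\sum_lc_{e_l}(x_l)=0\qquad\text{if }\ h_0+\sum_le_l=y,\quad\sum_lx_l=\eta,\quad x_l\in S_{e_l}\cap J.\tag{6}$$
Let $n(e,h)$ be the dimension of the space of functions $c_e$ that occur in solutions. We must show that $\sum_hn(e,h)=o(q^d)$ for each $e$. Degrees in which $n(e,h)=o(q)$ uniformly contribute an acceptable amount.

Call $e$ *regular* in degree $h$ if $e+h_0$ is neither thin nor cothin. We claim that for regular $e$,
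$$c_e(x)=c_e(x')\qquad\text{whenever }x,x'\in S_e\cap J\text{ and }x+x'\in K_{d-2}.\tag{7}$$

If $e+h_0$ is full or lies outside $\hat\Gamma$, then $c_e=0$. Otherwise take $e_2,\dots,e_d$ from (T3) for the class $e+h_0$. Write $x+x'=\delta_2+\dots+\delta_{d-1}$ with $\delta_l\in K$, and choose $\zeta\neq 0$ with $\delta_2\in\pi(\mathbb F\otimes\zeta)$. By (J2), some $k$ in this subgroup has $x+\eta+k$ and $x'+\eta+k$ in $J$.

Use (6) four times. In position $1$ put $x$ or $x'$. In positions $2,\dots,d-1$ put
$$(k,0,\dots,0)\qquad\text{or}\qquad(k+\delta_2,\delta_3,\dots,\delta_{d-1}).$$
The last entry is then $x+\eta+k$ or $x'+\eta+k$, which is allowed because $e_d$ is full. Subtracting the two equations with $x'$ in position $1$ from the two with $x$ gives (7).

Consider the graph on $S_e\cap J$ defined by (7).

- If $e$ is thin, every vertex is adjacent to $0$, so $c_e$ is constant.
- If $e$ is full, there are at most $8\nu$ components, by (J3) and Lemma 4(b).
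- If $e$ is cothin, the same bound holds for the components that avoid $K^+$. By (J1), there are $o(q)$ others.

Thus $n(e,h)=o(q)$ for regular $e$.

**Step 3: type 0, the other classes.** Here $\kappa$ denotes a thin class. The completions used for $(*)$ show the following.

- If $e+h_0=\gamma_\kappa$, then $c_e(x)=0$ unless $x+\eta\in K_{d-1}$, and $c_e$ is determined linearly by $c_\kappa$.
- If $e+h_0=\kappa$, then $c_e(x)=0$ when $x+\eta\in K^+$, and $c_e$ is determined linearly by $c_\kappa$ and $c_{\gamma_\kappa}$.

It therefore suffices to treat three cases.

*Case (i): $e$ is thin and $e+h_0=\kappa$.* We use the sampling argument familiar from locally decodable codes [KT]. Let $x=\xi\otimes\zeta\ne0$ with $x+\eta\notin K^+$. By (J3), at least $|K|/(4\nu)$ elements $x_2=\xi'\otimes\zeta'$ occur together with $x_1=x$ in an equation (6) with classes $(e,\kappa,\dots,\kappa,\gamma_\kappa)$.

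Replacing $(x,x_2)$ by $(\xi\otimes(\zeta+\zeta'),(\xi+\xi')\otimes\zeta')$ preserves the sum. Hence
$$c_e(x)=c_e(\xi\otimes(\zeta+\zeta'))+c_\kappa((\xi+\xi')\otimes\zeta')-c_\kappa(\xi'\otimes\zeta').$$
Discard the $O(2^\nu)$ choices with $\xi'\in\{0,\xi\}$ or $\zeta'\in\{0,\zeta\}$. We can keep at least $2^\nu/(8\nu)$ choices with distinct $\zeta'$. Their triples of arguments on the right-hand side are pairwise disjoint.

Select each element of $K$ independently with probability $1/\nu$, obtaining a set $B$. The probability that $B$ contains none of these triples is $o(1)$, uniformly in $x$ and $\eta$. So some $B$ of size $o(q)$ contains such a triple for all but $o(q)$ of the elements $x$. Then $c_e$ is determined by $c_e|_B$, $c_\kappa|_B$ and $o(q)$ further values. Thus $n(e,h)=o(q)$.

*Case (ii): $e$ is thin and $e+h_0=\gamma_\kappa$.* If $\kappa$ is regular, Step 2 suffices. Otherwise $(e,\kappa+h_0,\kappa,\dots,\kappa)$ is a $d$-tuple in $T$ with sum $y$, so $e=\kappa$ by (T2).

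Consider all $\eta$ together. The unknown $c_\kappa(x)$ in degree $(\gamma_\kappa-\kappa,\eta)$ corresponds to the unique pair $(x,\sigma)\in D_1\times D_{d-1}$ with $\pi(x+\sigma)=\eta$. Suppose that $M=x+\sigma$ has rank $d$. Then (6) gives $\sum_lc_\kappa(x_l)=0$ on every decomposition of $M$. By Lemma 3, $c_\kappa$ is constant on $E(M)$, and hence zero there. Only the $o(q^d)$ unknowns belonging to degenerate pairs remain.

*Case (iii): $e$ is cothin and $e+h_0=\kappa$.* Here $\kappa+h_0\notin\hat\Gamma$, so $c_\kappa=0$. If $\gamma_\kappa$ is regular, Step 2 suffices. Otherwise $(e,\gamma_\kappa+h_0,\kappa,\dots,\kappa)$ is a $d$-tuple in $T$ with sum $y$, so $e=\gamma_\kappa$. Then (6) gives
$$c_e(x)+c_e(x')=0\qquad\text{for }x,x'\in C\cap J\text{ with }x+x'+\eta\in K_{d-2}.$$
In this graph, $c_e$ vanishes on every component that meets $K^++\eta$. By (J3) and Lemma 4(b), there are at most $8\nu$ other components. Thus $n(e,h)\le8\nu$.

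This proves that $\dim\ker\rho=o(q^d)$.

**Step 4: the parameter $\theta$.** Suppose $\rho(X)+g_\theta=0$. Consider the type 0 part of $X$ in degree $(y+\varepsilon,\eta)$. It satisfies (6), except on the classes $(\alpha,\beta,\dots,\beta)$, where the sum equals $-\theta(x_1+\dots+x_d)$.

The classes $\beta$ and $\beta'$ are regular in this degree. The proof of (7) used only tuples containing a full class. So $c_\beta$ and $c_{\beta'}$ are still constant. Comparing the equations on $(\alpha,\beta,\dots,\beta)$ and $(\alpha,\beta',\dots,\beta')$ gives
$$\theta(M)=(d-1)(c_{\beta'}-c_\beta)\qquad\text{for all }M\in D_d\text{ with }\pi(M)=\eta.$$
Hence $\theta$ factors through $\pi$. Such functions form a space of dimension at most $|W|=o(q^d)$, and (b) follows. ∎

## 6. A family with too many parameters

Let $c_0=|\mathrm{GL}_{d-1}(\mathbb F_2)|/|\mathrm{GL}_d(\mathbb F_2)|$. By (4) and (J1), the ratio $|D_d|/|\mathcal J|$ is at least a constant times $\nu q$, whereas $|K^+|=O(q)$. We now **fix** $\nu$ so large that the space in Proposition 6(b) has dimension at most $|D_d|/2$, and
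$$\frac{c_0|D_d|}{20d^2|\mathcal J|}\ \ge\ (|\hat\Gamma|+3)|K^+|+1.\tag{8}$$

Let $\mathcal M'$ and $D_j'$ be defined like $\mathcal M$ and $D_j$, for a second matrix size $\nu'\to\infty$. Put
$$N=|D'_{d-1}|,\qquad n_0=|\mathcal J||D_1'|.$$
By (4), $N$ has the same order of magnitude as $n_0^{d-1}$.

**Proposition 7.** *For large $\nu'$ there are an integer $m$ with $N\le m=O(N)$ and an affine family $F_\theta$, defined over $\mathbb Q$, of concise symmetric tensors on $\mathbb C^m$ of border rank $m$, with the following property.*

*For each $n$ with $n_0\le n\le5d^2n_0$, there is a polynomial map $H$ from a vector space to the symmetric tensors on $\mathbb C^n$ such that:*

1. *every value of $H$ is a pullback of some $F_\theta$;*
2. *the image $\mathcal L$ of the differential of $H$ at $0$ has dimension at least $(m+N)n$;*
3. *an entry of a tensor in $\mathcal L$ is zero whenever two or more of its indices exceed $n_0$.*

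*Proof.* **The algebra.** Regard the group algebra $\mathbb C[\mathcal M\times\mathcal M']$ as the algebra of functions on the character group. Let $P$ be the span of $D_1\times D_1'$. Then $P^j$ is the span of $D_j\times D_j'$.

Choose a set $Z'$ of $N$ characters of $\mathcal M'$ such that $D'_{d-1}$ restricts to a basis of $\mathcal R'=\mathbb C^{Z'}$. Let $\lambda'$ be summation over $Z'$, and let $P'\subset\mathcal R'$ be the span of $D_1'$. Using $\pi$, regard $Z_0=\widehat W\times Z'$ as a set of characters of $\mathcal M\times\mathcal M'$. Then $\mathbb C^{Z_0}=\mathbb C[W]\otimes\mathcal R'$, and restriction to $Z_0$ is injective on $P^{d-1}$.

We enlarge $Z_0$ to make $P$ closed. For a set of characters $Z\supset Z_0$, put
$$\bar P(Z)=\{r\in P^{d-1}:(rP^{d-2})|_Z\subset P^{d-1}|_Z\}.$$
This space contains $P$ and shrinks as $Z$ grows.

Let $r\in\bar P(Z_0)$ restrict to $\sum_w[w]\otimes r_w$. If $r_w\ne0$, then $w+K_{d-2}\subset K_{d-1}$, so $w\in K^+$. Hence $\dim\bar P(Z_0)\le|K^+|N$.

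Suppose $r\in\bar P(Z)\setminus P$. Some group element occurring in $r$ has a component of rank at least two. So $rs\notin P^{d-1}$ for some $s\in D_{d-2}\times D_{d-2}'$. There is a unique $r'\in P^{d-1}$ with $(rs)|_Z=r'|_Z$. Adding to $Z$ a character at which $rs-r'$ is nonzero removes $r$ from $\bar P(Z)$.

After at most $|K^+|N$ additions we reach $\bar P(Z)=P$. Since $1\in P$, this says that $P|_Z$ is closed in $\mathcal R=\mathbb C^Z$.

Every function $\theta$ on $D_d\times D_d'$ defines a symmetric form on $P$: its value on $d$ basis elements is $\theta$ of their sum. With the first argument fixed, this form is a linear function of the product of the others. So it is admissible. Proposition 2 now gives concise tensors $F_\theta$ of border rank
$$m=|\hat\Gamma||Z|\le\big(|Y|+(|\hat\Gamma|+3)|K^+|\big)N.\tag{9}$$
They are defined over $\mathbb Q$, because all characters used take values $\pm1$.

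**The map $H$.** Let $E=\bigoplus_{i\in I}i\otimes E_i\subset\mathbb C^I\otimes\mathcal R'$, where $E_i=P'$ for $i\in\{\alpha,\beta,\beta'\}\times K$ and $E_i=\mathcal R'$ otherwise. Define $\iota:E\to V\oplus A/V$ as follows.

- For thin $\kappa$, $x\in K$ and $x'\in D_1'$, send $(\kappa,x)\otimes x'$ to $(x,x')|_Z[\kappa]\in V$.
- For any other $i=(e,w)$ and $r\in\mathcal R'$, extend the function $[w]\otimes r$ by zero from $Z_0$ to $Z$, and place it in $\mathcal R[e]$. If $i\in S$, this vector lies in $V$, and it is $\iota(i\otimes r)$. If $i\in U$, take $1/|W|$ times its class in $A/V$.

By orthogonality of the characters of $W$,
$$\iota^*F_0(i_1\otimes r_1,\dots,i_d\otimes r_d)=f(i_1,\dots,i_d)\,\lambda'(r_1\cdots r_d).$$
When $r_l=x_l'\in D_1'$ and $M=\sum x_l'$, the corresponding value of $\iota^*(F_\theta-F_0)$ is $g_{\theta(\cdot,M)}(i_1,\dots,i_d)$.

The space $E$ contains both $E_0=\mathbb C^{\mathcal J}\otimes P'$ and $\mathbb C^Y\otimes\mathcal R'$. Write $\mathbb C^n=E_0\oplus\mathbb C^{n-n_0}$. Let $X_0:\mathbb C^n\to E$ be the inclusion on $E_0$ and zero on the second summand. Define
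$$H(X,\theta)=(X_0+X)^*\iota^*F_\theta,\qquad X\in\operatorname{Hom}(\mathbb C^n,\mathbb C^Y\otimes\mathcal R').$$
Properties 1 and 3 follow directly. The domain of $H$ has dimension $n|Y|N+|D_d||D_d'|$.

**The differential.** Let $(X,\theta)$ lie in the kernel of the differential at $0$. Evaluate with one argument in $\mathbb C^{n-n_0}$ and the others in $E_0$. Proposition 6(a) and the equality $(P')^{d-1}=\mathcal R'$ show that $X$ vanishes on $\mathbb C^{n-n_0}$.

For $(x',\sigma')\in D_1'\times D_{d-1}'$, define $X_{x',\sigma'}:\mathbb C^{\mathcal J}\to\mathbb C^Y$ by contracting $X(i\otimes x')$ with the functional $r\mapsto\lambda'(r\sigma')$. These maps determine $X$. For $x_1',\dots,x_d'\in D_1'$ with sum $M$, the kernel equation is
$$\sum_{j=1}^d\rho_j\big(X_{x_j',\,M+x_j'}\big)+g_{\theta(\cdot,M)}=0.$$

Suppose $M$ has rank $d$. Each $\rho_j$ is injective by Proposition 6(a). So Lemma 3 shows that $X_{x',M+x'}$ is the same map $X_M$ for all $x'\in E(M)$. The pair $(X_M,\theta(\cdot,M))$ lies in the space of Proposition 6(b), of dimension at most $|D_d|/2$.

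The remaining unknowns belong to degenerate pairs or to matrices $M\in D'_{d-1}$. Since $\nu$ is fixed, there are $o(|D_d'|)$ of them. Therefore
$$\dim\mathcal L\ge n|Y|N+\big(\tfrac12-o(1)\big)|D_d||D_d'|.$$
By (4), $|D_d'|=(c_0+o(1))|D_1'|N$. Using $n\le5d^2|\mathcal J||D_1'|$, and then (8) and (9), we obtain for large $\nu'$
$$\frac{\dim\mathcal L}{n}\ge|Y|N+\frac{c_0|D_d|}{20d^2|\mathcal J|}N\ge m+N.\qquad∎$$

**Proof of Theorem B.** Take $n=n_0$ in Proposition 7. If every $F_\theta$ has symmetric border rank at most $r$, then so does every value of $H$. Hence $rn\ge\dim\mathcal L\ge(m+N)n$.

So $\underline R_S(F_\theta)\ge m+N$ for some $\theta$, and therefore on a nonempty Zariski open set of $\theta$. Choose a rational point of this set and clear denominators. Since $m=O(N)$ and $m\to\infty$ with $\nu'$, the theorem follows. ∎

## 7. Filling the space of symmetric tensors

For a vector space $\mathcal S$ of degree-$d$ forms in $n$ variables, let $\operatorname{jr}(\mathcal S)$ be the dimension of $\{\mathrm df_p:f\in\mathcal S\}$ at a general point $p$. By the Jacobian criterion, this is the transcendence degree of $\mathcal S$.

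The next lemma adapts Ådlandsvik's stationarity argument [Ad], as used by Blomenhofer and Casarotti [BC].

**Lemma 8.** *Let $\mathcal S_0\ne0$ be such a space, and let $\mu$ be the maximum of $\dim\mathcal S/\operatorname{jr}(\mathcal S)$ over its nonzero subspaces. Then no nonzero element of $\mathcal S_0$ is singular at $\lfloor\mu\rfloor+n$ general points.*

*Proof.* Let $\mathcal S_k\subset\mathcal S_0$ consist of the forms singular at general points $p_1,\dots,p_k$. The integers $r_k=\operatorname{jr}(\mathcal S_k)$ are nonincreasing and at most $n$. It suffices to show that $r_k=r_{k+1}=r>0$ is impossible when $k\ge\lfloor\mu\rfloor$.

Suppose it occurs. For general $(p,p_1,\dots,p_{k+1})$, the spaces of differentials at $p$ of $\mathcal S_k$ and of $\mathcal S_{k+1}$ coincide. As a rational map to a Grassmannian, this common space is symmetric in $p_1,\dots,p_{k+1}$ and independent of $p_{k+1}$. So it depends only on $p$. Call it $\mathcal E(p)$.

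Put
$$\mathcal S=\{f\in\mathcal S_0:\mathrm df_p\in\mathcal E(p)\text{ for general }p\}.$$
This fixed space contains $\mathcal S_k$ for general $p_1,\dots,p_k$, and it has $\operatorname{jr}(\mathcal S)=r$. For $j\le k$, the space $\mathcal S\cap\mathcal S_j$ lies between $\mathcal S_k$ and $\mathcal S$, so it also has Jacobian rank $r$. Hence each of the $k$ points imposes exactly $r$ new conditions on $\mathcal S$. Therefore
$$\dim\mathcal S=kr+\dim\mathcal S_k\ge(k+1)r>\mu r,$$
a contradiction. ∎

**Lemma 9.** *Let $n\ge d^2n_0$. Suppose $\mathcal S_0$ contains every degree-$d$ monomial whose degree in the first $n_0$ variables is at most one. Then every nonzero subspace $\mathcal S\subset\mathcal S_0$ satisfies*
$$\frac{\dim\mathcal S}{\operatorname{jr}(\mathcal S)}\le\frac{\dim\mathcal S_0}{n}+O_d(n^{d-2}).$$

*Proof.* We may assume that $n$ is large. Fix a monomial order, and let $\Omega\subset\Omega_0$ be the sets of leading exponents of $\mathcal S$ and $\mathcal S_0$. Their sizes are the dimensions of these spaces.

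Let $r=n-k$ be the dimension of the linear span of $\Omega$. Forms with linearly independent leading exponents are algebraically independent, so $r\le\operatorname{jr}(\mathcal S)$. It suffices to bound $|\Omega|/r$.

*Suppose $k\ge n/d^2$.* The set $\Omega$ lies in an affine space of dimension $r-1$, so it projects injectively to some $r-1$ coordinates. Thus $|\Omega|\le\binom{r-1+d}{d}$, and
$$|\Omega|/r\le(1-d^{-2})g(n)+O(n^{d-2}).$$
On the other hand, at most $\binom{n_0+1}{2}\binom{n+d-3}{d-2}$ monomials lie outside $\Omega_0$. Hence
$$|\Omega_0|/n\ge\big(1-\tfrac12d^{-2}\big)g(n)-O(n^{d-2}),$$
which proves the bound in this case.

*Suppose $k<n/d^2$.* The case $k=0$ is immediate, so let $k\ge1$. Choose $k$ variables whose unit vectors form a basis of $\mathbb Q^n/\operatorname{span}\Omega$.

Take a squarefree monomial of degree $d-1$ that avoids these variables and the first $n_0$. Multiplying it by each chosen variable gives $k$ elements of $\Omega_0$, at most one of which lies in $\Omega$. All the products obtained in this way are distinct. Since $d(1-2/d^2)^{d-1}>1$, we get
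$$|\Omega_0|-|\Omega|\ge(k-1)\binom{n-n_0-k}{d-1}\ge(k-1)g(n)\ge(k-1)\frac{|\Omega_0|}{n}.$$
So $|\Omega|\le(r+1)|\Omega_0|/n$. As $r\ge n/2$, the bound follows. ∎

**Proof of Theorem A.** When $\nu'$ increases by one, $n_0$ is multiplied by $4+o(1)$. So for every large $n$ we can choose $\nu'$ with $d^2n_0\le n\le5d^2n_0$. Then $N\ge c\,g(n)$ for a constant $c>0$ depending only on $d$. Take $m$, $H$ and $\mathcal L$ from Proposition 7.

The dual of the space of symmetric tensors is the space of degree-$d$ forms on $(\mathbb C^n)^*$, where a form pairs with $\ell^{\otimes d}$ by evaluation at $\ell$. A form annihilates the image of the differential of $\ell\mapsto\ell^{\otimes d}$ exactly when it is singular at $\ell$.

Put $\mathcal S_0=\mathcal L^\perp$. By property 2 of Proposition 7,
$$\dim\mathcal S_0\le n\big(g(n)-m-N\big).$$
By property 3, and since $d\ge3$, the space $\mathcal S_0$ satisfies the hypothesis of Lemma 9. Lemmas 8 and 9 give an integer
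$$s\le g(n)-m-N+O(n^{d-2})$$
such that no nonzero element of $\mathcal S_0$ is singular at $s$ general points.

Consequently the polynomial map
$$(X,\theta,\ell_1,\dots,\ell_s)\longmapsto H(X,\theta)+\sum_{j=1}^s\ell_j^{\otimes d}$$
has surjective differential at $(0,0,\ell_1,\dots,\ell_s)$ for general $\ell_j$. Its image is therefore dense in the space of symmetric tensors. Every tensor in the image has border rank at most $m+s$, and this is a closed condition. Hence every symmetric tensor $F$ on $\mathbb C^n$ satisfies
$$\underline R(F)\le m+s\le g(n)-N+O(n^{d-2})\le(1-c/2)\,g(n)$$
for large $n$. ∎
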